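\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\bE{{\mathbb{E}}}
\def\bP{{\mathbb{P}}}
\def\bR{{\mathbb{R}}}
\def\bT{{\mathbb{T}}}
\def\E{{\mathbf{E}}}
\def\PP{{\mathbf{P}}}
\def\bb{{\mathbf{b}}}
\def\cD{{\mathcal{D}}}
\def\cE{{\mathcal{E}}}
\def\cI{{\mathcal{I}}}
\def\cZ{{\mathcal{Z}}}
\def\hker{\mathfrak{p}}
\def\FS{\mathfrak{P}}
\def\fa{\mathfrak{a}}
\def\St{{\mathrm{St}}}
\def\ep{\varepsilon}
\newcommand\bel[1]{\begin{equation}\label{#1}}
\newcommand\ee{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Planar PAM]
{Time-Homogeneous Parabolic Anderson Model in Two Space Dimensions:
Tracy--Widom Fluctuations of the Fundamental Solution}
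\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60H15; Secondary 60K35, 60H40, 82B44}
\keywords{Directed Landscape, KPZ Universality, Space White Noise, Wick Product}

\begin{abstract}
The heat equation in the plane with a time-independent white noise
potential is isotropic and has no known exact solution, yet it is
expected to be in the KPZ universality class. We prove that the
logarithm of its fundamental solution at time $N$ and distance
$N^{\kappa}$ has GUE Tracy--Widom fluctuations for every
$\kappa\in(6/5,3/2)$, and that the joint fluctuations at several points
are those of the directed landscape. For the Wick-It\^{o}-Skorokhod
interpretation, the existence of such a range of $\kappa$ was
conjectured by Quastel, Ram\'{\i}rez, and Vir\'{a}g. The same
conclusions are proved for the renormalized Stratonovich interpretation.
\end{abstract}
\maketitle

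\section{Introduction}
\label{sec:Intro}

Let $\dot W$ be a Gaussian white noise on $\bR^d$, and consider it as a
time-independent potential in the heat equation. There are two standard
ways to do so:
\begin{enumerate}
\item with the Wick product,
\bel{eq:W}
\frac{\partial u(t,z)}{\partial t}=\frac12\Delta u(t,z)
+u(t,z)\diamond\dot W(z);
\ee
\item with the ordinary (Stratonovich) product, renormalized if $d>1$,
\bel{eq:S}
\frac{\partial u(t,z)}{\partial t}=\frac12\Delta u(t,z)
+u(t,z)\cdot\dot W(z).
\ee
\end{enumerate}

If $d=1$, then the chaos expansion is an effective tool for \eqref{eq:W}.
Kim and Lototsky \cite{KL} use it to construct the fundamental solution
on an interval, to bound all of its moments, and to find its space-time
regularity.

If $d=2$, then the chaos series converges only for small $t$ \cite{Hu}.
Quastel, Ram\'{\i}rez, and Vir\'{a}g \cite{QRV} construct an integrable
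fundamental solution $\FS(t,z,z')$ for all $t$. It is the partition
function of an undirected polymer in a rotation-invariant environment,
which makes it a test of KPZ universality away from directed and exactly
solvable models. They prove that $\FS(N,0,(0,N^{\kappa}))$, normalized,
converges for $\kappa=3/2$ to the solution at time one of the
one-dimensional stochastic heat equation. They conjecture
\cite[Conjecture 7]{QRV} that its logarithm has a GUE Tracy--Widom limit
for all $\kappa$ in some interval $(\kappa_c,3/2)$, and they ask whether
this can be shown for even one value of $\kappa$. For \eqref{eq:S}, the
crossover at $\kappa=3/2$ is left in \cite{QRV} to future work.
Tracy--Widom fluctuations for planar random Schr\"{o}dinger operators
have been observed numerically \cite{SOP}, and proved for a lattice
operator built from the log-gamma polymer \cite{KV}.

This paper proves the conjectured limit. With $\hker$ denoting the planar
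heat kernel and $z_N=(0,N^{\kappa})$, we show that
\bel{eq:TW}
\frac{\log\big(\FS(N,0,z_N)/\hker(N,z_N)\big)+N^{3-2\kappa}/24}
{2^{-1/3}N^{1-2\kappa/3}}\ \Longrightarrow\ \mathrm{TW}_{\mathrm{GUE}},
\qquad \frac65<\kappa<\frac32.
\ee
In the same range, the finite-dimensional distributions converge to those
of the directed landscape \cite{DOV}. Both statements also hold for
\eqref{eq:S}, with a different non-random centering. For \eqref{eq:W},
the leading term $-N^{3-2\kappa}/24$ is correct for every
$\kappa\in(1,3/2)$. We do not determine the fluctuations for
$\kappa\le6/5$, and so we do not identify the smallest possible
$\kappa_c$.

By Brownian scaling, \eqref{eq:TW} concerns a polymer of length $n$ at
inverse temperature $n^{-\alpha}$, $1/7<\alpha<1/4$. This is an
undirected version of the intermediate disorder regime of \cite{AKQ}. For
directed lattice polymers, Tracy--Widom limits in part of that regime are
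proved in \cite{KQ,Ran} by exchanging the random weights, one at a time,
for log-gamma weights. Here it is the paths that differ from those of a
solvable model, and the partition function has infinite variance.

We therefore keep the noise and exchange the path. The quantity we
estimate is the expected \emph{ratio} of $\FS$ and the solution of the
one-dimensional equation driven by the same noise. The Cameron--Martin
formula turns it into an average over a single path, as in the
size-biasing of polymers and of Gaussian multiplicative chaos
\cite{Bir,Sha,QRV}. The function being averaged is complicated. It
belongs, however, to a simple class on which a planar path and a directed
path can be compared uniformly, by Lindeberg's method.

Section \ref{sec:FS} recalls the fundamental solutions and the known
limit theorems. Section \ref{sec:Ratio} contains the formula for the
ratio. Section \ref{sec:Reg} removes irregular paths, and Section
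\ref{sec:Repl} carries out the exchange. The main results for
\eqref{eq:W} are in Section \ref{sec:Wick}. Section \ref{sec:SI} studies
self-intersections, which leads in Section \ref{sec:Str} to the main
results for \eqref{eq:S}. Section \ref{sec:FD} lists what remains open.

The notations are as follows:
$$
\hker(t,z)=\frac{e^{-|z|^2/(2t)}}{2\pi t},\ z\in\bR^2;\qquad
q(t,x)=\frac{e^{-x^2/(2t)}}{\sqrt{2\pi t}},\ x\in\bR;
$$
$$
\bT^k=\{s\in\bR^k:\ 0<s_1<\dots<s_k<1\}.
$$
The symbols $\bE,\bP$ refer to the noise, and $\E,\PP$ to Brownian paths
independent of it. The norm of a random variable in $L_p$ is
$\|\cdot\|_p$. The occupation measure of a path $\omega$ is
$\mu_{\omega}$, and, for a function $V$ on $\bR^2$,
$$
V(\omega)=\int V\,d\mu_{\omega}=\int V(\omega_r)\,dr.
$$

\section{The Fundamental Solutions}
\label{sec:FS}

Let $B$ be a planar Brownian bridge from $z$ to $z'$ in time $t$. By
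\cite[Theorems 2 and 3]{QRV}, the law of $\dot W+\mu_B$ is absolutely
continuous with respect to the law of $\dot W$, and the density is
$\FS(t,z,z')/\hker(t,z'-z)$.

Let $\varphi_{\delta}(z)=\delta^{-2}\varphi_1(z/\delta)$, where
$\varphi_1$ is a smooth radial probability density with compact support.
The fundamental solution of \eqref{eq:S} is the limit in probability
\bel{eq:St}
\FS^{\St}(t,z,z')=\lim_{\delta\to0}\delta^{t/\pi}\,\hker(t,z'-z)\,
\E\exp\Big(\int_0^t(\varphi_{\delta}*\dot W)(B_s)\,ds\Big);
\ee
see \cite{HL,KPZ}. All our estimates are uniform in small $\delta$, and
no other property of this limit is used.

Given a large speed $v$, define a new white noise
$\xi(x,y)=v^2\dot W(vx,v^3y)$, and, with $T=t-s>0$, put
\bel{eq:U}
U_v(s,x;t,x')=v^2\sqrt{2\pi T}\,e^{v^4T/2}\,
\FS\big(v^2T,(vx,v^3s),(vx',v^3t)\big).
\ee
This is the scaling of \cite[Theorem 6]{QRV}. The prefactor is such that
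$U_v/q(T,x'-x)=\FS/\hker$. Define $U_v^{\St}$ in the same way from
$\FS^{\St}$. The point in \eqref{eq:TW} corresponds to
\bel{eq:dict}
v=N^{\kappa-1},\qquad T=N^{3-2\kappa}.
\ee

Let $\cZ(s,x;t,x')$ be the fundamental solution of the It\^{o} equation
$\cZ_y=\frac12\cZ_{xx}+\cZ\,\xi$, in which the second coordinate $y$
plays the role of time. Its law does not depend on $v$. The next theorem
is the only input from integrable probability.

\begin{theorem}
\label{th:known}
As $T\to\infty$, the following hold.

(1) \cite{ACQ} The random variable
$(T/2)^{-1/3}\big(\log\cZ(0,0;T,0)+T/24\big)$ converges in law to
$\mathrm{TW}_{\mathrm{GUE}}$.

(2) \cite{Wu} The finite-dimensional distributions of
\bel{eq:DL}
(T/2)^{-1/3}\Big(\log\cZ\big(Ts,2^{1/3}T^{2/3}x;\,Tt,2^{1/3}T^{2/3}x'\big)
+\frac{T(t-s)}{24}\Big)
\ee
converge to those of the directed landscape $\mathcal{L}(x,s;x',t)$.
\end{theorem}

By translation invariance, it is enough to compare $U_v$ and $\cZ$ at
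$(0,0;T,\theta T)$. Put $\ep=v^{-2}$, and let $\bb=(b,\tilde b)$ be a
standard planar Brownian bridge from $0$ to $0$ on $[0,T]$. In the
coordinates of $\xi$, the bridge $B$ becomes the {\tt planar path}
$$
\gamma_r=(X_r,Y_r),\qquad X_r=\theta r+b_r,\quad
Y_r=r+\ep\,\tilde b_r,\quad 0\le r\le T.
$$
The {\tt directed path} is $\gamma^0_r=(X_r,r)$. Thus $U_v/q$ is the
density of the law of $\xi+\mu_{\gamma}$. By \cite[Theorem 4]{QRV},
$\cZ/q$ is the density of the law of $\xi+\mu_{\gamma^0}$.

Let $\varphi$ be the probability density $\varphi_{\delta}$ written in
the new coordinates. For a path $\omega$, define
$$
f_{\omega}=\varphi*\mu_{\omega},\qquad
\cE(\omega)=\exp\Big(\xi(f_{\omega})-\tfrac12(f_{\omega},f_{\omega})\Big),
$$
where $(\cdot,\cdot)$ is the inner product in $L_2(\bR^2)$. Set
$Z=\E\,\cE(\gamma)$ and $Z^0=\E\,\cE(\gamma^0)$.

\begin{proposition}
\label{prop:moll}
As $\delta\to0$, $Z\to U_v/q$ and $Z^0\to\cZ/q$ in $L_1$.
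\end{proposition}

\begin{proof}
Add an independent Gaussian field to $\varphi*\xi$ so as to obtain a
white noise $\xi'$. The operator $F\mapsto\bE[F(\xi)\,|\,\xi'=\cdot\,]$
is a contraction in $L_1$, and it convolves every chaos kernel with
$\varphi$ in each variable. Hence it converges strongly to the identity,
first in $L_2$ and then, by density, in $L_1$. If $F$ is the density of
the law of $\xi+\mu_{\gamma}$, then its image is the density of the law
of $\xi+f_{\gamma}$. By the Cameron--Martin formula, this is $Z$. The
argument for $\gamma^0$ is the same.
\end{proof}

\section{Ratios of Partition Functions}
\label{sec:Ratio}

In this section we reduce the comparison of two partition functions to a
question that does not involve the noise.

\begin{definition}
A {\tt potential of size $K$} is a bounded measurable function $V\ge0$
on $\bR^2$ such that $\int V(x,y)\,dx\le K$ for every $y$. A {\tt weight
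of size $K$} is a function of paths of the form
$$
\Phi(\omega)=\Big(\int e^{V(\omega)}\,\nu(dV)\Big)^{-1},
$$
where $\nu$ is a finite non-zero measure on a measurably parametrized
family of potentials of size $K$. The weight is {\tt normalized} if $\nu$
is a probability measure.
\end{definition}

A weight is a decreasing function of the occupation measure. In
particular, it is defined on finite collections of paths. If all paths in
a collection but one are fixed, then, as a function of the remaining
path, $\Phi$ is a constant multiple of a normalized weight of the same
size.

\begin{proposition}
\label{prop:ratio}
Let $P_1,P_2$ be finite non-zero measures on paths, and put
$Z_i=\int\cE\,dP_i$. Assume that the second coordinate of $P_2$-almost
every path has an occupation density bounded by $K$. Then there is a
random weight $\Phi$ of size $K$, determined by $\xi$ and $P_2$, such
that
$$
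\bE\,\frac{Z_1}{Z_2}=\bE\int\Phi\,dP_1,\qquad \bE\int\Phi\,dP_2=1.
$$
\end{proposition}

\begin{proof}
For $P_2$-almost every $\omega'$, the function
$V_{\omega'}=\varphi*\varphi*\mu_{\omega'}$ is a potential of size $K$,
and $(f_{\omega},f_{\omega'})=V_{\omega'}(\omega)$. By the
Cameron--Martin formula, $\bE[\cE(\omega)/Z_2]=\bE\,\Phi(\omega)$, where
$$
\Phi(\omega)=\frac1{Z_2(\xi+f_{\omega})}
=\Big(\int e^{V_{\omega'}(\omega)}\,\cE(\omega')\,P_2(d\omega')\Big)^{-1}.
$$
Integrate this with respect to $P_1$, and then with respect to $P_2$.
\end{proof}

\begin{lemma}
\label{lm:mom}
Let $\omega$ be a path of duration $t$ whose first coordinate is a
standard Brownian bridge with arbitrary endpoints, independent of the
second coordinate. If $V,V_1,\dots,V_k$ are potentials of size $K$, then
$$
\E\prod_{i=1}^kV_i(\omega)\le
\frac{k!\,\sqrt{\pi}\,\big(K\sqrt{t/2}\,\big)^k}{\Gamma((k+1)/2)},
\qquad \E\,e^{V(\omega)}\le Ce^{K^2t}.
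$$
\end{lemma}

\begin{proof}
Condition on the second coordinate. Take $k$ times that cut $[0,t]$ into
gaps $g_0,\dots,g_k$. The joint density of the first coordinate at these
times is at most $(2\pi)^{-k/2}t^{1/2}\prod_ig_i^{-1/2}$, and integration
against the potentials gives a factor of at most $K^k$. The integral of
$\prod_ig_i^{-1/2}$ over ordered times equals
$t^{(k-1)/2}\pi^{(k+1)/2}/\Gamma((k+1)/2)$. This proves the first
inequality. The second follows by summing the exponential series.
\end{proof}

\section{Regular Paths}
\label{sec:Reg}

Here we show that no weight of moderate size can force the path to be
irregular. A direct bound on the probability of irregular paths would not
suffice, because a weight can vary by a factor exponential in $T$.

From now on, fix $M\ge1$ and $\eta\in(0,1/10)$, and assume that
\bel{eq:range}
1\le T\le\ep^{-M},\qquad|\theta|\le1.
\ee
Put
$$
\eta_0=\eta/200,\qquad\lambda=\ep^{-\eta_0},\qquad
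K=\lambda^5,\qquad\Lambda=\lambda^6.
$$
All weights and potentials have size $K$ unless stated otherwise. All
statements are for $\ep$ small enough in terms of $M$ and $\eta$.
Constants $C,c$ may depend on $M$ and $\eta$, but not on
$\ep,T,\theta,\delta$, or the weight.

Choose $J$ so that $\tau=2^{-J}T\in(\ep^2/2,\ep^2]$. Then
$J\le C\log(1/\ep)$. A {\tt dyadic interval} is obtained from $[0,T]$ by
at most $J$ bisections. It is {\tt minimal} if its length is $\tau$, and
its {\tt ancestors} are the dyadic intervals that strictly contain it.
For a dyadic interval $I$, let $\bb^I$ be $\bb$ minus its linear
interpolation on $I$. This is a Brownian bridge, independent of the
values of $\bb$ outside the interior of $I$.

\begin{definition}
A non-minimal interval $I$ is {\tt bad} if
$|\bb^I|>\lambda|I|^{1/2}+\Lambda|I|$ at the midpoint of $I$. A minimal
interval $I$ is {\tt bad} if $\max|\bb^I|>\lambda\tau^{1/2}$, or if the
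occupation density of $Y$ restricted to $I$ exceeds $\lambda^2$
somewhere. The event that no dyadic interval is bad is denoted by $\cD$.
\end{definition}

\begin{lemma}
\label{lm:reg}
(1) On $\cD$, for all $r,r'$, with $d=|r-r'|$,
\bel{eq:mod}
|\bb_r-\bb_{r'}|\le C\lambda(d+\ep^2)^{1/2}+C\Lambda Jd.
\ee
This also holds for the endpoints of any interval without bad ancestors.

(2) On $\cD$, the occupation density of $Y$ is at most $K$.

(3) If $I$ has no bad ancestors, then the conditional probability that
$I$ is bad, given $\bb$ outside $I$, is at most
$p_I=C\exp(-c\lambda^2-2\Lambda^2|I|)$.
\end{lemma}

\begin{proof}
(1) As in L\'{e}vy's construction, write $\bb$ as a sum of tent functions
over the non-minimal intervals, plus the bridges on the minimal ones. The
tents of width $l$ contribute at most
$2\min(1,d/l)(\lambda l^{1/2}+\Lambda l)$ to the increment, and the
bridges at most $2\lambda\ep$. Sum over $l$. The increment across a
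dyadic interval involves only the tents of its ancestors.

(2) If $Y_r=Y_{r'}$, then $d\le\ep|\bb_r-\bb_{r'}|$. Since
$\ep\Lambda J\to0$, inequality \eqref{eq:mod} gives
$d\le C\lambda^2\ep^2$. Hence each level is visited during at most
$C\lambda^2$ minimal intervals, and the occupation density is at most
$C\lambda^4\le K$.

(3) For non-minimal $I$, this is the Gaussian tail bound. For minimal
$I$, we have $\Lambda^2|I|\le1$, and only the occupation density needs an
argument. By scaling, its maximum is at most the maximal local time of a
standard bridge on $[0,1]$ from $0$ to some $a$. Part (1) gives
$|a|\le C\lambda$. Each half of this bridge has density at most
$\sqrt2\,e^{a^2/2}$ with respect to Wiener measure, and the maximal local
time of Brownian motion has a Gaussian tail \cite{Cs}. The probability is
therefore at most $C\exp(C\lambda^2-c\lambda^4)$.
\end{proof}

The proof of the next result is a Peierls-type argument.

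\begin{proposition}
\label{prop:surg}
For every weight $\Phi$,
$$
\E\,\Phi(\gamma)\le(1+\ep)\,\E[\Phi(\gamma);\cD],\qquad
\E\,\Phi(\gamma^0)\le(1+\ep)\,\E[\Phi(\gamma^0);\cD].
$$
\end{proposition}

\begin{proof}
The proof is the same for both paths. Let $\cI$ be a family of dyadic
intervals with disjoint interiors. Let $A_{\cI}$ be the event that every
bad interval is contained in a member of $\cI$. Let $\Phi_{\cI}$ be the
value of $\Phi$ on the path with the time intervals of $\cI$ deleted.
Both are determined by $\bb$ outside $\cI$. The maximal bad intervals
form the family $\cI$ exactly when $A_{\cI}$ occurs and every $I\in\cI$
is bad. Call this event $B_{\cI}$. Since $\Phi\le\Phi_{\cI}$,
\bel{eq:up}
\E[\Phi;B_{\cI}]\le\E[\Phi_{\cI};A_{\cI}]\prod_{I\in\cI}p_I.
\ee

Now condition on $\bb$ outside $\cI$, on the event $A_{\cI}$. Let $G_I$
be the event that no dyadic interval contained in $I$, including $I$
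itself, is bad. These events are conditionally independent. The number of
dyadic intervals is polynomial in $1/\ep$. A union bound over the maximal
bad subintervals, with Lemma \ref{lm:reg}(3), therefore shows that $G_I$
has conditional probability at least $1-\ep^2$. By Lemma \ref{lm:mom},
the conditional expectation of $1/\Phi$, given also all the $G_I$, is at
most $\Phi_{\cI}^{-1}\prod_ICe^{K^2|I|}$. Jensen's inequality gives
\bel{eq:low}
\E[\Phi;\cD]\ge\E[\Phi_{\cI};A_{\cI}]\prod_{I\in\cI}ce^{-K^2|I|}.
\ee

Since $K\le\Lambda$, inequalities \eqref{eq:up} and \eqref{eq:low} imply
$$
\E[\Phi;B_{\cI}]\le\big(Ce^{-c\lambda^2}\big)^{\#\cI}\,\E[\Phi;\cD].
$$
The sum of these factors over all $\cI$ is at most
$(1+Ce^{-c\lambda^2})^{2^{J+1}}\le1+\ep$.
\end{proof}

\section{From Planar Paths to Directed Paths}
\label{sec:Repl}

The aim of this section is to compare $\E\,\Phi(\gamma)$ with
$\E\,\Phi(\gamma^0)$, uniformly over all weights. Let $h$ be the dyadic
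length in $(\lambda^{-24}/2,\lambda^{-24}]$, and put
$$
n=T/h,\qquad\rho=\ep\lambda^2h^{-1/2}.
$$
A {\tt planar piece} from $(x,y)$ to $(x',y')$ is the path $\gamma$ on a
time interval of length $h$, conditioned on these endpoints. A
{\tt directed piece} is the path $r\mapsto(\beta_r,r)$, $y\le r\le y'$,
where $\beta$ is a Brownian bridge from $x$ to $x'$. The endpoints are
{\tt admissible} if
$$
|x'-x|\le\lambda^2h^{1/2},\qquad|y'-y-h|\le\rho h.
$$

\begin{lemma}
\label{lm:piece}
Let $\omega$ and $\omega^0$ be a planar and a directed piece with the
same admissible endpoints. For all potentials $V_1,\dots,V_k$,
$$
\Big|\E\prod_{i=1}^kV_i(\omega)-\E\prod_{i=1}^kV_i(\omega^0)\Big|
\le C_k\,\rho\lambda^4.
$$
\end{lemma}

\begin{proof}
Put $h'=y'-y$, $\sigma^2=h'/h$, $a=(x'-x)h^{-1/2}$, and
$\ep'=\ep h^{1/2}/h'$. Then $|\sigma^2-1|\le\rho$, $|a|\le\lambda^2$,
and $\ep'\le\rho$. Replace each $V_i$ with
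$hV_i(x+h^{1/2}\,\cdot\,,y+h'\,\cdot\,)$, which has size
$Kh^{1/2}\le1$. With independent standard bridges $b,\tilde b$ on
$[0,1]$, the two functionals become
$$
\int_0^1V_i(as+b_s,\,s+\ep'\tilde b_s)\,ds,\qquad
\sigma^2\int_0^1V_i(as+\sigma b_s,\,s)\,ds.
$$
The factor $\sigma^2$ in front of the integral produces an error
$O(\rho)$, and we drop it.

For $s\in\bT^k$, let $g_0,\dots,g_k$ be the gaps. Put
$\underline g=\min_ig_i$ and $\Pi(s)=\prod_ig_i^{-1/2}$. The density of
$(as_i+\sigma b_{s_i})_{i\le k}$ is
$$
P^{\sigma}_s(x)=\frac1{q(\sigma^2,0)}
\prod_{i=0}^kq\big(\sigma^2g_i,\,x_{i+1}-x_i-ag_i\big),
\qquad x_0=0,\ x_{k+1}=a.
$$
For $y\in\bR^k$, define
$$
F^{\sigma}(s,y)=\int_{\bR^k}P^{\sigma}_s(x)\prod_{i=1}^kV_i(x_i,y_i)\,dx
\le C\,\Pi(s).
$$
After ordering the times and relabeling the potentials, we have to compare
\bel{eq:two}
\E\int_{\bT^k}F^1\big(s,(s_i+\ep'\tilde b_{s_i})_{i\le k}\big)\,ds
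\qquad\text{and}\qquad\int_{\bT^k}F^{\sigma}(y,y)\,dy.
\ee
No regularity of $F^{\sigma}$ in its second argument is available, so we
use a change of variables.

Let $\zeta_0,\dots,\zeta_k$ be iid standard Gaussian. For fixed $s$, the
vector $(s_i+\ep'\tilde b_{s_i})$ has the same law as the vector $y(s)$
with gaps
$$
g_i'=g_i+\ep'\Big(\sqrt{g_i}\,\zeta_i-g_i\sum_j\sqrt{g_j}\,\zeta_j\Big).
$$
Use the same $\zeta$ for all $s$. The event $\max_i|\zeta_i|>\lambda$
contributes $O(\rho)$ to \eqref{eq:two}, so fix $\zeta$ outside this
event. Put $g_*=\rho^2\lambda^4$. On the convex set
$\{\underline g\ge g_*\}$,
$$
|g_i'-g_i|\le C\rho\lambda\sqrt{g_i}\le\frac{Cg_i}{\lambda},\qquad
\Big|\frac{\partial y}{\partial s}-\mathrm{Id}\Big|
\le\frac{C\rho\lambda}{\sqrt{\underline g}}\le\frac C{\lambda}.
$$
Hence $s\mapsto y(s)$ maps this set injectively into $\bT^k$. The image
contains every point $y$ whose gaps are all at least $2g_*$. Indeed, the
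map $s\mapsto y+s-y(s)$ preserves the compact convex set of those $s$
whose gaps lie between $1/2$ and $3/2$ times the gaps of $y$, and so it
has a fixed point.

Since $q\le t^{-1/2}$, $|q_x|\le t^{-1}$, and $|q_t|\le t^{-3/2}$,
comparing the factors one at a time gives
$$
\sup_x\big|P^1_s(x)-P^{\sigma}_{y(s)}(x)\big|
\le C\rho\lambda^3\,\underline g^{-1/2}\,\Pi(s).
$$
Consequently, on $\{\underline g\ge g_*\}$,
$$
\Big|F^1(s,y(s))-F^{\sigma}(y(s),y(s))\det\frac{\partial y}{\partial s}\Big|
\le C\rho\lambda^3\,\underline g^{-1/2}\,\Pi(s).
$$
The function $\Pi$ is a multiple of a Dirichlet density, under which each
gap has the Beta$(1/2,k/2)$ law. Therefore
$$
\int_{\underline g\ge g_*}\underline g^{-1/2}\,\Pi(s)\,ds
\le C\log\frac1{g_*}\le\lambda,\qquad
\int_{\underline g<2g_*}\Pi(s)\,ds\le C\sqrt{g_*}=C\rho\lambda^2.
$$
The first bound controls the error of the change of variables. The second
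controls the parts of the two integrals in \eqref{eq:two} that it does
not cover.
\end{proof}

\begin{lemma}
\label{lm:taylor}
Let $\psi$ be a normalized weight and $k_0=\lceil1/\eta_0\rceil$. There
is a function $\Psi$ of paths with the following properties.
\begin{enumerate}
\item It is a linear combination of averages of products
$V_1(\omega)\cdots V_k(\omega)$, $0\le k<k_0$, and the absolute values of
the coefficients add up to at most $C$.
\item If $\omega$ is a planar piece with arbitrary endpoints, or a
directed piece with admissible endpoints, then
$\|\psi(\omega)-\Psi(\omega)\|_2\le\ep$.
\end{enumerate}
For the same pieces, $\psi\le1$ and $\E\,\psi(\omega)\ge c$.
\end{lemma}

\begin{proof}
Write $\langle\cdot\rangle$ for the average with respect to $\nu$, and
put $\psi_t=1/\langle e^{tV(\omega)}\rangle$. The $k$-th derivative of
$\psi_t$ equals $\psi_t$ times a universal linear combination of products
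of the tilted moments $\langle V^je^{tV}\rangle/\langle e^{tV}\rangle$,
of total degree $k$. Since $V\ge0$, H\"{o}lder's inequality bounds this
derivative by $C_k\langle V^ke^V\rangle$ for $0\le t\le1$.

Let $\Psi$ be the Taylor polynomial of degree $k_0-1$ at $t=0$, evaluated
at $t=1$. By Lemma \ref{lm:mom}, the $L_2$ norm of the remainder is at
most $C(Kh^{1/2})^{k_0}\le C\lambda^{-7k_0}\le\ep$. Finally,
$\E\,\psi\ge1/\langle\E\,e^V\rangle\ge c$.
\end{proof}

\begin{theorem}
\label{th:key}
For every weight $\Phi$,
$$
\Big|\log\frac{\E\,\Phi(\gamma)}{\E\,\Phi(\gamma^0)}\Big|
\le\ep\lambda^{43}\,T.
$$
\end{theorem}

\begin{proof}
Let $y_j=Y_{jh}$, $0\le j\le n$. Define the {\tt skeleton} of $\gamma$ as
$(X_{jh},y_j)_j$. When the $y_j$ increase, define the skeleton of
$\gamma^0$ as $(X_{y_j},y_j)_j$. Call a skeleton admissible if every pair
of consecutive points is admissible. By \eqref{eq:mod}, both skeletons
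are admissible on $\cD$. By Proposition \ref{prop:surg}, we may therefore
restrict each expectation to admissible skeletons, at the cost of a
factor $1+\ep$.

The sequence $(y_j)$ is common to both skeletons. Given this sequence,
the densities of the first coordinates are
$$
\frac{\prod_jq(h,x_{j+1}-x_j)}{q(T,\theta T)}\qquad\text{and}\qquad
\frac{\prod_jq(y_{j+1}-y_j,x_{j+1}-x_j)}{q(T,\theta T)}.
$$
On admissible skeletons, their ratio is $\exp O(n\rho\lambda^4)$.

Given its skeleton, $\gamma$ consists of independent planar pieces, and
$\gamma^0$ consists of independent directed pieces. Exchange them one at
a time. With the other pieces fixed, $\Phi$ is a multiple of a normalized
weight. By Lemmas \ref{lm:piece} and \ref{lm:taylor}, each exchange
multiplies the expectation by $1+O(\rho\lambda^4)$. It remains to note
that $n\rho\lambda^4\le C\ep\lambda^{42}T$.
\end{proof}

\section{Fluctuations of the Wick Solution}
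\label{sec:Wick}

We can now compare the planar equation \eqref{eq:W} with the
one-dimensional equation, and read off the limit theorems.

\begin{theorem}
\label{th:Wick}
For every $M\ge1$ and $\eta>0$ there is a $v_0$ such that, whenever
$v\ge v_0$, $1\le T=t-s\le v^M$, and $|x'-x|\le T$,
\bel{eq:main}
\bE\cosh\Big(\log\frac{U_v(s,x;t,x')}{\cZ(s,x;t,x')}\Big)
\le\exp\big(v^{-2+\eta}\,T\big).
\ee
\end{theorem}

\begin{proof}
We may assume that $\eta<1/10$. Put $\Delta=\ep\lambda^{43}T$. The second
coordinate of $\gamma^0$ has occupation density at most one. Apply
Proposition \ref{prop:ratio} with $Z_2=Z^0$, and then apply Theorem
\ref{th:key} for each realization of the noise:
$$
\bE\,\frac Z{Z^0}=\bE\,\E\,\Phi(\gamma)
\le e^{\Delta}\,\bE\,\E\,\Phi(\gamma^0)=e^{\Delta}.
$$
Next, by Lemma \ref{lm:reg}(2), Proposition \ref{prop:ratio} applies with
$Z_2=\E[\cE(\gamma);\cD]\le Z$. For the corresponding weight, Theorem
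\ref{th:key} and Proposition \ref{prop:surg} give
$$
\bE\,\frac{Z^0}Z\le\bE\,\E\,\Phi(\gamma^0)
\le(1+\ep)e^{\Delta}\,\bE\,\E[\Phi(\gamma);\cD]=(1+\ep)e^{\Delta}.
$$
Since $\lambda=v^{\eta/100}$, we have $\Delta+\ep\le v^{-2+\eta}T$.
Average the two bounds and let $\delta\to0$, using Proposition
\ref{prop:moll} and Fatou's lemma.
\end{proof}

\begin{corollary}
\label{cor:Wick}
(1) If $1<\kappa<3/2$, then, in probability,
$$
N^{2\kappa-3}\log\frac{\FS(N,0,z_N)}{\hker(N,z_N)}\to-\frac1{24}.
$$

(2) If $6/5<\kappa<3/2$, then the Tracy--Widom limit \eqref{eq:TW} holds.

(3) If $5/4<\kappa\le3/2$, then $U_v(0,0;T,0)/\cZ(0,0;T,0)\to1$ in
probability, with $v,T$ from \eqref{eq:dict}.

(4) Suppose that $T\to\infty$ and $T\le v^{c}$ for some $c<3$. Then the
finite-dimensional distributions of \eqref{eq:DL}, with $U_v$ in place of
$\cZ$, converge to those of the directed landscape.
\end{corollary}

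\begin{proof}
By \eqref{eq:main} and Markov's inequality, for $r>0$,
\bel{eq:tail}
\bP\Big(\Big|\log\frac{U_v}{\cZ}\Big|>r\Big)
\le\frac{\exp(v^{-2+\eta}T)-1}{\cosh r-1}.
\ee
Thus $\log(U_v/\cZ)=O(1+v^{-2+\eta}T)$ in probability, and it tends to
zero if $v^{-2+\eta}T\to0$. By \eqref{eq:dict}, $v^{-2}T=N^{5-4\kappa}$.
For small $\eta$, the quantity $v^{-2+\eta}T$ is $o(T)$ in case (1),
$o(T^{1/3})$ in cases (2) and (4), and $o(1)$ in case (3). Now apply
Theorem \ref{th:known}, noting that $\log q(T,0)=O(\log T)$. In case (4),
use \eqref{eq:tail} at each of the finitely many points. The noise $\xi$
is the same for all of them.
\end{proof}

\section{Self-Intersections}
\label{sec:SI}

Formula \eqref{eq:St} differs from the Wick formula by the exponential of
the renormalized self-intersection local time. For large times, this
factor is not integrable in the limit $\delta\to0$. In this section we
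show that, for most realizations of the noise, only short loops matter,
and that short loops are nearly independent of any weight.

It is convenient to use isotropic units, in which $\gamma$ becomes
$$
\big(\ep^{-1}X_{\ep^2s},\ \ep^{-2}Y_{\ep^2s}\big),\qquad
0\le s\le T\ep^{-2}.
$$
This is a standard planar bridge with mean velocity $(\ep\theta,1)$. Let
$R$ be $\varphi*\varphi$ in these units. It is a radial probability
density with $0\le\widehat R\le1$. We take $\delta$ so small that $R$ is
supported in the unit disk. For paths written in these units, define
$$
\alpha(\omega,\omega')=\iint R(\omega_s-\omega'_{s'})\,ds\,ds',\qquad
S(\omega)=\tfrac12\alpha(\omega,\omega)-c_R\,t,
$$
where $t$ is the duration of $\omega$ and
$c_R=\int_0^1(R*\hker(r,\cdot))(0)\,dr$. Then
$(f_{\omega},f_{\omega'})=\ep\,\alpha(\omega,\omega')$. Hence
$e^{\ep S}\cE$ is multiplicative under concatenation of paths. For a set
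$A$ of paths, put
$$
Z^{\St}(A)=\E\big[e^{\ep S(\gamma)}\cE(\gamma);A\big],
$$
and write $Z^{\St}$ if there is no restriction. The difference
$c_R-\pi^{-1}\log(1/\delta)$ converges as $\delta\to0$. By \eqref{eq:St},
$Z^{\St}$ therefore converges to $U_v^{\St}/q$ times a positive constant
that depends only on $v$ and $T$.

The first lemma follows the classical arguments of Rosen \cite{Ros} and
Le Gall \cite{LG}. We include the proof because we need uniformity in the
endpoints.

\begin{lemma}
\label{lm:ilt}
Let $\omega,\omega'$ be independent standard planar bridges of duration
at most one, and let $D$ be the distance between the endpoints of
$\omega$. For $p\ge1$, uniformly in $R$ and in the endpoints,
$$
\|\alpha(\omega,\omega')\|_p+\|S(\omega)^+\|_p\le Cp,\qquad
\|S(\omega)\|_p\le C\big(p+\log(2+D)\big).
$$
If the endpoints are moved by at most $d$, by adding affine functions,
then $\alpha$ and $S$ change by at most $C_p\,d^{1-\eta_0}$ in $L_p$.
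\end{lemma}

\begin{proof}
Each half of a bridge, run from its pinned end, is an affine function
plus a process whose law has density at most $2$ with respect to Wiener
measure. For $\alpha$, we may thus assume that both paths are Brownian
motions plus non-random functions. Write $R$ as a Fourier integral, and
let $W$ be a planar Brownian motion. For even $k$,
$\E\,\alpha^k\le\int F^2$, where
$$
F(p_1,\dots,p_k)=\int_{[0,1]^k}\E\,e^{i\sum_jp_j\cdot W_{s_j}}\,ds
\le e^k\sum_{\sigma}\prod_{j=1}^k\Big(k+\tfrac12|P_j^{\sigma}|^2\Big)^{-1}.
$$
Here $\sigma$ runs over permutations, and
$P^{\sigma}_j=p_{\sigma(j)}+\dots+p_{\sigma(k)}$. The $L_2$ norm of $F$
is at most $k!\,e^k(2\pi/k)^{k/2}$, and so $\|\alpha\|_k\le Ck$.

When the endpoints move, the $k$-th moment of the change is at most
$(Cd)^{k(1-\eta_0)}\int F^2\prod_j|p_j|^{1-\eta_0}$. This integral is
finite, because
$|p_{\sigma(j)}|\le(1+|P^{\sigma}_j|)(1+|P^{\sigma}_{j+1}|)$ and
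$(1+|P|)^{-2-2\eta_0}$ is integrable on $\bR^2$.

Next, $S(\omega)$ is the sum of $S$ for the two halves of $\omega$ and of
$\alpha$ between them. The last term is covered by conditioning on the
midpoint. It is thus enough to treat $S$ for a Brownian motion with drift
$w$ on $[0,t]$, where $t\le1$ and $|w|\le D/t$.

By repeated bisection, $S-\E S$ is a sum over generations $i\ge0$.
Generation $i$ consists of $2^i$ independent centered terms. By scaling,
each of them is $2^{-i}t$ times a centered variable $\alpha$ of the kind
already treated. Generation $i$ therefore has $L_p$ norm at most
$Cp\,2^{-i/2}$, and its change has norm at most
$C_p\,2^{-i/2}t\,(d/\sqrt t)^{1-\eta_0}$. Both bounds are summable.

Finally,
$$
\E S=\int_0^t(t-r)\,(R*\hker(r,\cdot))(wr)\,dr-c_Rt.
$$
This is bounded at $w=0$, and it is largest there because
$\widehat R\ge0$. Passing from $w$ to $w'$ changes it by at most
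$$
Ct\int_0^t\min\big(r^{-1},|w-w'|r^{-1/2}\big)\,dr
\le Ct\log\big(1+|w-w'|\sqrt t\,\big).
$$
This gives the remaining claims.
\end{proof}

Define the event $\cD'$ in the same way as $\cD$, but with
$\Lambda'=\ep^{-9/10}$ in place of $\Lambda$, and without the condition on
the occup density of $Y$. Then $\cD\subset\cD'$, and \eqref{eq:mod} holds on
$\cD'$ with $\Lambda'$.

\begin{proposition}
\label{prop:quenched}
With $\bP$-probability at least $1-\ep$, we have
$Z^{\St}\le(1+\ep)Z^{\St}(\cD')$.
\end{proposition}

\begin{proof}
For $\mathbf z=(z,z')\in\bR^4$, let $\omega$ be the bridge from $z$ to
$z'$ of duration $\tau\ep^{-2}\le1$. For an event $H$ determined by its
centered part, put
$Q_H(\mathbf z)=\E[e^{\ep S(\omega)}\cE(\omega);H]$. Write $Q$ if $H$ is
the whole space, and $Q'$ if $H$ is the event that makes a minimal
interval bad in the sense of $\cD'$.

By hypercontractivity \cite[Theorem 1.4.1]{Nu}, for a signed measure $P$
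on paths and $p\ge2$,
$$
\Big\|\int\cE\,dP\Big\|_p^2\le
\iint e^{(p-1)\ep\alpha(\omega,\omega')}\,P(d\omega)\,P(d\omega').
$$
Together with Lemma \ref{lm:ilt}, this shows that, for fixed $p$, small
$\ep$, and $|\mathbf z-\mathbf z'|\le2$,
$$
\|Q(\mathbf z)-1\|_p^2\le C_p\,\ep\log(2+|\mathbf z|),\qquad
\|Q_H(\mathbf z)\|_p^2\le C_p\,\PP(H),
$$
$$
\|Q_H(\mathbf z)-Q_H(\mathbf z')\|_p^2
\le C_p\,\ep\,\PP(H)\,|\mathbf z-\mathbf z'|^{1/2}.
$$
For $Q'$ we have $\PP(H)\le Ce^{-c\lambda^2}$. Put $A=2M+4$. Apply
Kolmogorov's criterion on each unit cube, with $p$ large, and sum over
the cubes. With probability at least $1-\ep$, for all $\mathbf z$,
\bel{eq:Q}
|Q(\mathbf z)-1|\le\ep^{1/4}(1+\ep^A|\mathbf z|),\qquad
Q'(\mathbf z)\le\ep^{2A}(1+\ep^A|\mathbf z|).
\ee

Fix such a realization of the noise. As in Proposition \ref{prop:surg},
decompose according to the family $\cI$ of maximal bad intervals, now in
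the sense of $\cD'$. Given the path outside $\cI$, multiplicativity makes
the expectation factor over $I\in\cI$. In isotropic units, the path at
the endpoints of an interval without bad ancestors lies in the disk of
radius $\ep^{-A}$.

A minimal bad interval gives a factor $Q'\le C\ep^{2A}$. A non-minimal
bad interval $I$ gives the expectation, over the event that $I$ is bad,
of a product of $|I|/\tau$ factors $Q$. By \eqref{eq:Q}, the Gaussian
tail of the maximum of a bridge, and $\ep^A(|I|/\tau)^{3/2}\le1$, this
product has $L_2$ norm at most $C\exp(C\ep^{-7/4}|I|)$. By the
Cauchy--Schwarz inequality, the factor is at most
$$
C\exp\big(-\lambda^2-\ep^{-9/5}|I|+C\ep^{-7/4}|I|\big).
$$
If instead we require that $I$ contain no bad interval, the factor is an
expectation of products of $Q-Q'\ge1-C\ep^{1/4}$ over an event of
probability at least $1/2$. It is therefore at least
$\frac12\exp(-C\ep^{-7/4}|I|)$.

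The ratio of the bad factor to the good one is at most $C\ep^{2A}$ in
all cases. Summing over $\cI$ gives
$(1+C\ep^{2A})^{2^{J+1}}\le1+\ep$.
\end{proof}

Cut the path into dyadic {\tt blocks} whose duration $\ell$ in isotropic
units lies in $(\lambda^3/2,\lambda^3]$. Put $w_*=(0,1)$. Since
$\ep\Lambda'J\to0$, inequality \eqref{eq:mod} shows that, on $\cD'$, the
mean velocity over any time interval of duration at least $\ell$ is
within $1/2$ of $w_*$. Hence, on $\cD'$, $\alpha$ vanishes between
non-adjacent blocks.

A planar piece has duration $L=h\ep^{-2}$. If its blocks are
$\omega_1,\omega_2,\dots$, define
$$
S^{\mathrm{loc}}=\sum_jA_j,\qquad
A_j=S(\omega_j)+\alpha(\omega_j,\omega_{j+1}),
$$
where the last term has no $\alpha$. Let $A_j(w)$ be the full two-block
term evaluated on a Brownian motion $W$ with added drift $w$, and put
$m(w)=\E A_j(w)/\ell$. Cut the blocks into parts of duration at most one
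and condition on their endpoints. Lemma \ref{lm:ilt} then gives
\bel{eq:A}
\begin{split}
\|A_j(w)\|_p&\le C\ell^2\big(p+\log(2+|w|)\big),\\
\|A_j(w)-A_j(w')\|_p&\le C_p\,\ell^3|w-w'|^{1-\eta_0}.
\end{split}
\ee
Differentiating the Girsanov density, we also get
\bel{eq:m}
|m(w)|+|\nabla m(w)|+|\nabla^2m(w)|\le C\ell^2\log(2+|w|).
\ee

\begin{lemma}
\label{lm:self}
There is a number $c_*\in[1/2,2]$, depending only on $\ell$, $L$, $\ep$,
$\eta$, and $R$, with the following property. Let $\omega$ be a planar
piece with mean velocity $w$, where $|w-w_*|\le1$, and put
$\bar S=\ep\big(S^{\mathrm{loc}}-Lm(w)\big)$. Then
$\|e^{\bar S}\|_2\le C$ and, for every normalized weight $\psi$,
\bel{eq:self}
\big|\E[e^{\bar S}\psi(\omega)]-c_*\,\E\,\psi(\omega)\big|
\le C\ep\lambda^{10}\big(1+L^{1/2}|w-w_*|\big).
\ee
\end{lemma}

\begin{proof}
Every term $A_j$ depends only on the first two thirds of the piece, or
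only on the last two thirds. On each of these, the increments have
density at most $3$ with respect to those of a Brownian motion with drift
$w$. For that motion, the terms with $j$ of a given parity are
independent. By \eqref{eq:A} and Bernstein's inequality,
$$
\|\bar S\|_p\le Cp\,\ep\ell^2L^{1/2}\le Cp\lambda^{-6},\qquad p\ge1.
$$
This bounds the exponential moments of $\bar S$. It also allows us to
replace $e^{\bar S}$ with its Taylor polynomial of degree $k_0-1$, with
an error of at most $\ep$ in $L_2$. By Lemma \ref{lm:taylor}, we may
replace $\psi$ with $\Psi$. It is thus enough to study the moments of
$\bar S$ given the positions of the path at $k<k_0$ times.

Let these times cut the piece into gaps of durations $t_0,\dots,t_k$,
with mean velocities $w_0,\dots,w_k$. Put $\zeta_i=\sqrt{t_i}\,(w_i-w)$,
and note that $\sum_it_i(w_i-w)=0$. Let $W$ be a Brownian motion on
$[0,L]$, and let $W^i$ be its increment over gap $i$. The conditioned
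path is obtained by adding to $W$, on gap $i$, the drift
$\tilde w_i=w_i-W^i/t_i$. Define
$$
\Xi=\sum_j\big(A_j(w_*)-\ell m(w_*)\big)-\nabla m(w_*)\cdot W_L,
$$
where the sum is over the full two-block terms. The law of $\Xi$ does not
depend on $w$ or on the conditioning, and
$\|\ep\Xi\|_p\le C_p\lambda^{-6}$. We claim that
\bel{eq:couple}
\big\|S^{\mathrm{loc}}-Lm(w)-\Xi\big\|_p
\le C_p\,\lambda^{10}\big(1+L^{1/2}|w-w_*|\big)(1+|\zeta|)^3.
\ee

Call a quantity \emph{small} if it satisfies the bound in
\eqref{eq:couple}. In both $S^{\mathrm{loc}}$ and $\Xi$, the last term
and the boundedly many terms that meet two gaps are small, by Lemma
\ref{lm:ilt}. For a gap with $t_i\ge1$, let
$$
\Sigma_i(w')=\sum_j\big(A_j(w')-\ell m(w')\big),
$$
where the sum is over the terms contained in the gap. By \eqref{eq:A} and
independence,
$\|\Sigma_i(w')-\Sigma_i(w'')\|_p\le
C_p\ell^3t_i^{1/2}|w'-w''|^{1-\eta_0}$.
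Kolmogorov's criterion on the disks of radii $r,2r,4r,\dots$ gives
$$
\Big\|\sup_{w'}\frac{|\Sigma_i(w')-\Sigma_i(w_*)|}{1+|w'-w_*|/r}\Big\|_p
\le C_p\,\ell^3t_i^{1/2}r^{1-\eta_0},\qquad r>0.
$$
Take $r=|w-w_*|+(1+|\zeta_i|)t_i^{-1/2}$. Since
$t_i^{\eta_0/2}\le\lambda$, the difference
$\Sigma_i(\tilde w_i)-\Sigma_i(w_*)$ is small.

Up to a small error, what remains of the contribution of gap $i$ is
$t_im(\tilde w_i)$. By \eqref{eq:m} and Taylor's formula, the difference
between it and
\bel{eq:lin}
t_im(w)+\nabla m(w)\cdot t_i(w_i-w)-\nabla m(w_*)\cdot W^i
\ee
is small. A gap with $t_i<1$ contains no terms, and then \eqref{eq:lin}
is itself small. The sum of \eqref{eq:lin} over all gaps is
$Lm(w)-\nabla m(w_*)\cdot W_L$. This proves \eqref{eq:couple}.

Since $\ep\lambda^{10}(1+L^{1/2})\le1$, it follows that, for $j<k_0$, the
$j$-th conditional moment of $\bar S$ differs from $\E(\ep\Xi)^j$ by at
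most the right-hand side of \eqref{eq:self} times $(1+|\zeta|)^{3j}$.
This polynomial factor changes the first estimate of Lemma \ref{lm:mom}
only by a constant. Indeed, the density used there contains the Gaussian
factor $\exp(-\frac12\sum_i\zeta_{i,1}^2)$ in the first coordinates of
the $\zeta_i$. The second coordinates are independent of the first, and
are centered Gaussian with variance at most one. Thus \eqref{eq:self}
holds with $c_*=\sum_{j<k_0}\E(\ep\Xi)^j/j!$.
\end{proof}

\section{Fluctuations of the Stratonovich Solution}
\label{sec:Str}

In this section we remove the self-intersections piece by piece, and so
extend Section \ref{sec:Wick} to equation \eqref{eq:S}. As before,
$\Delta=\ep\lambda^{43}T$.

\begin{proposition}
\label{prop:remove}
Put $a_{\delta}=n\big(\ep Lm(w_*)+\log c_*\big)$. For every weight
$\Phi$,
$$
\E\big[e^{\ep S(\gamma)}\Phi(\gamma);\cD'\big]
\le e^{a_{\delta}+\Delta}\,\E\,\Phi(\gamma),\qquad
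\E\big[e^{\ep S(\gamma)}\Phi(\gamma);\cD\big]
\ge e^{a_{\delta}-\Delta}\,\E\,\Phi(\gamma).
$$
\end{proposition}

\begin{proof}
Condition on the skeleton of $\gamma$. Let $w_j$ be the mean velocity of
piece $j$, and let $\bar S_j$ be the corresponding variable from Lemma
\ref{lm:self}. Let $\alpha_j\ge0$ be the value of $\alpha$ between the
last block of piece $j$ and the first block of piece $j+1$, with
$\alpha_n=0$. Put $e_j=\ep\lambda^{10}(1+L|w_j-w_*|^2)$. On $\cD'$, we
have $|w_j-w_*|\le1$ and
\bel{eq:split}
\ep S(\gamma)=\sum_j\big(\bar S_j+\ep\alpha_j+\ep Lm(w_j)\big).
\ee
Moreover, by \eqref{eq:m},
$$
\sum_j\ep Lm(w_j)=n\ep Lm(w_*)+O\Big(\sum_je_j\Big).
$$
The linear terms cancel because $\sum_j(w_j-w_*)$ is horizontal and $m$
is even in the first coordinate.

\emph{Lower bound.} Let $\cD_h\supset\cD$ be the event that no interval
longer than $h$ is bad. It is determined by the skeleton. On it,
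$e_j\le C\ep\lambda^{12}$, and each piece contains a bad interval with
conditional probability at most $\ep^2$. Drop the $\alpha_j$ from
\eqref{eq:split}. Then remove, one piece at a time, both the factor
$e^{\bar S_j}$ and the requirement that the piece contain no bad
interval. By Lemmas \ref{lm:taylor} and \ref{lm:self}, each step produces
a factor of at least $c_*(1-C\ep\lambda^{12})$. We are left with
$\E[\Phi(\gamma);\cD_h]$, which is at least $\E\,\Phi(\gamma)/(1+\ep)$ by
Proposition \ref{prop:surg}. The total error in the exponent is
$O(\ep\lambda^{36}T)$.

\emph{Upper bound.} After using \eqref{eq:split}, keep only the
restriction $|w_j-w_*|\le1$. Treat the pieces in the order
$j=1,\dots,n$, and let $\E_j$ denote the expectation over piece $j$. Put
$$
D_1=0,\qquad
D_{j+1}=C_1\Big(\E_j\big(e^{\ep\alpha_j}-1\big)^4\Big)^{1/4}.
$$
Then $D_{j+1}$ is a function of piece $j+1$, and
$\|D_{j+1}\|_4\le C\ep\ell^2\le1$ by Lemma \ref{lm:ilt}. Choose the
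constant $C_1$ large enough. By Lemmas \ref{lm:taylor} and \ref{lm:self}
and H\"{o}lder's inequality, every normalized weight $\psi$ of piece $j$
satisfies
$$
\E_j\big[(1+D_j)\,e^{\bar S_j+\ep\alpha_j}\,\psi\big]
\le c_*(1+Ce_j)(1+D_{j+1})\,\E_j\psi.
$$
Iterating, we obtain
$$
\E\big[e^{\ep S(\gamma)}\Phi(\gamma);\cD'\big]
\le\exp\big(a_{\delta}+Cn\ep\lambda^{10}\big)\,\E[\Theta\,\Phi(\gamma)],
$$
where
$$
\Theta=\exp\Big(C\ep\lambda^{10}h^{-1}
\sum_j|\bb_{jh}-\bb_{(j-1)h}|^2\Big).
$$

Proposition \ref{prop:surg} remains true with $\Theta\Phi$ in place of
$\Phi$. Indeed, resampling an interval of length at most $h$ does not
change $\Theta$. For a longer interval $I$ without bad ancestors, the
factor of $\Theta$ that belongs to $I$ is at least one. By \eqref{eq:mod}
and the moment generating function of the $\chi^2$ law, its conditional
$L_2$ norm is at most $2e^{|I|}$. Hence $p_I$ in \eqref{eq:up} is
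replaced with $2e^{|I|}p_I^{1/2}$, which is still at most
$C\exp(-c\lambda^2-K^2|I|)$.

Finally, $\Theta\le\exp(Cn\ep\lambda^{12})$ on $\cD$, and the total error
in the exponent is again $O(\ep\lambda^{36}T)$.
\end{proof}

\begin{theorem}
\label{th:Str}
For every $M\ge1$ and $\eta>0$ there are a $v_0$ and non-random numbers
$\fa(v,T)$ such that, whenever $v\ge v_0$, $1\le T=t-s\le v^M$,
$|x'-x|\le T$, and $r>0$,
$$
\bP\Big(\Big|\log\frac{U^{\St}_v(s,x;t,x')}{\cZ(s,x;t,x')}-\fa(v,T)\Big|
>r+v^{-2}\Big)\le\frac{\exp(v^{-2+\eta}T)-1}{\cosh r-1}+v^{-2}.
$$
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:ratio}, first with $Z_2=Z^0$ and then with
$Z_2=Z^{\St}(\cD)$. By Theorem \ref{th:key} and Proposition
\ref{prop:remove},
$$
\bE\,\frac{Z^{\St}(\cD')}{Z^0}\le e^{a_{\delta}+2\Delta},\qquad
\bE\,\frac{Z^0}{Z^{\St}(\cD')}\le\bE\,\frac{Z^0}{Z^{\St}(\cD)}
\le e^{-a_{\delta}+2\Delta}.
$$
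We have $2\Delta\le v^{-2+\eta}T$. Markov's inequality, as in
\eqref{eq:tail}, and Proposition \ref{prop:quenched} now give the stated
bound for $\log(Z^{\St}/Z^0)-a_{\delta}$.

The number $a_{\delta}$ does not depend on $\theta$, and by \eqref{eq:m}
it is bounded uniformly in $\delta$. Let $\delta\to0$ along a sequence on
which it converges. The constant that relates $\lim Z^{\St}$ to
$U_v^{\St}/q$ is absorbed into $\fa(v,T)$.
\end{proof}

\begin{corollary}
\label{cor:Str}
(1) If $6/5<\kappa<3/2$, then there are non-random numbers $a_N$ such
that
$$
\frac{\log\FS^{\St}(N,0,z_N)-a_N}{2^{-1/3}N^{1-2\kappa/3}}
\ \Longrightarrow\ \mathrm{TW}_{\mathrm{GUE}}.
$$

(2) For a suitable choice of $\fa$, parts (3) and (4) of Corollary
\ref{cor:Wick} hold with $e^{-\fa(v,t-s)}U_v^{\St}(s,x;t,x')$ in place of
$U_v(s,x;t,x')$.
\end{corollary}

\begin{proof}
Repeat the proof of Corollary \ref{cor:Wick}, using Theorem \ref{th:Str}
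with small $\eta$ instead of \eqref{eq:tail}.
\end{proof}

\section{Further Directions}
\label{sec:FD}

The remarks in this section are expectations, not results.

\subsection{The Range $1<\kappa\le6/5$}

Theorems \ref{th:Wick} and \ref{th:Str} hold in this range, but their
error is no longer smaller than $T^{1/3}$. We expect $\log(U_v/\cZ)$ to
have variance of order $v^{-2}T$ when $\kappa$ is near $5/4$. If so, then
\eqref{eq:main} is optimal up to the factor $v^{\eta}$, and $5/4$ is the
exact threshold in Corollary \ref{cor:Wick}(3). Extending \eqref{eq:TW}
below $6/5$ would then require fractional moments of the ratio, or a
comparison in law only.

\subsection{Bounded Speed}

For $\kappa\le1$, the effective coupling $1/v$ does not tend to zero, and
there is no small parameter. It is natural to expect Tracy--Widom
fluctuations for \eqref{eq:W} at $\kappa=1$. For \eqref{eq:S}, the
solution is then dominated by high peaks of the potential \cite{KPZ}, so
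the two interpretations should no longer agree.

\begin{thebibliography}{99}

\bibitem{AKQ} T.~Alberts, K.~Khanin, and J.~Quastel, \emph{The
intermediate disorder regime for directed polymers in dimension $1+1$},
Ann. Probab. \textbf{42} (2014).

\bibitem{ACQ} G.~Amir, I.~Corwin, and J.~Quastel, \emph{Probability
distribution of the free energy of the continuum directed random polymer
in $1+1$ dimensions}, Comm. Pure Appl. Math. \textbf{64} (2011).

\bibitem{Bir} M.~Birkner, \emph{A condition for weak disorder for
directed polymers in random environment}, Electron. Commun. Probab.
\textbf{9} (2004).

\bibitem{Cs} E.~Cs\'{a}ki, \emph{An integral test for the supremum of
Wiener local time}, Probab. Theory Related Fields \textbf{83} (1989).

\bibitem{DOV} D.~Dauvergne, J.~Ortmann, and B.~Vir\'{a}g, \emph{The
directed landscape}, Acta Math. \textbf{229} (2022).

\bibitem{HL} M.~Hairer and C.~Labb\'{e}, \emph{A simple construction of
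the continuum parabolic Anderson model on $\mathbf{R}^2$}, Electron.
Commun. Probab. \textbf{20} (2015).

\bibitem{Hu} Y.~Hu, \emph{Chaos expansion of heat equations with white
noise potentials}, Potential Anal. \textbf{16} (2002).

\bibitem{KL} H.-J.~Kim and S.~V.~Lototsky, \emph{Time-homogeneous
parabolic Wick--Anderson model in one space dimension: regularity of
solution}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{5} (2017).

\bibitem{KPZ} W.~K\"{o}nig, N.~Perkowski, and W.~van Zuijlen,
\emph{Longtime asymptotics of the two-dimensional parabolic Anderson
model with white-noise potential}, Ann. Inst. Henri Poincar\'{e} Probab.
Stat. \textbf{58} (2022).

\bibitem{KV} M.~Kotowski and B.~Vir\'{a}g, \emph{Tracy--Widom
fluctuations in 2D random Schr\"{o}dinger operators}, Comm. Math. Phys.
\textbf{370} (2019).

\bibitem{KQ} A.~Krishnan and J.~Quastel, \emph{Tracy--Widom fluctuations
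for perturbations of the log-gamma polymer in intermediate disorder},
Ann. Appl. Probab. \textbf{28} (2018).

\bibitem{LG} J.-F.~Le Gall, \emph{Exponential moments for the
renormalized self-intersection local time of planar Brownian motion},
S\'{e}minaire de Probabilit\'{e}s XXVIII, Lecture Notes in Math. 1583,
Springer, 1994.

\bibitem{Nu} D.~Nualart, \emph{The Malliavin Calculus and Related
Topics}, 2nd ed., Springer, 2006.

\bibitem{QRV} J.~Quastel, A.~Ram\'{\i}rez, and B.~Vir\'{a}g, \emph{KPZ
fluctuations in the planar stochastic heat equation}, arXiv:2210.13607.

\bibitem{Ran} J.~Ransford, \emph{Universality of directed polymers in the
intermediate disorder regime}, arXiv:2304.04871.

\bibitem{Ros} J.~Rosen, \emph{A local time approach to the
self-intersections of Brownian paths in space}, Comm. Math. Phys.
\textbf{88} (1983).

\bibitem{Sha} A.~Shamov, \emph{On Gaussian multiplicative chaos},
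J. Funct. Anal. \textbf{270} (2016).

\bibitem{SOP} A.~M.~Somoza, M.~Ortu\~{n}o, and J.~Prior, \emph{Universal
distribution functions in two-dimensional localized systems}, Phys. Rev.
Lett. \textbf{99} (2007).

\bibitem{Wu} X.~Wu, \emph{The KPZ equation and the directed landscape},
arXiv:2301.00547.

\end{thebibliography}

\end{document}
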